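\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\gm}{\hat{\mathfrak g}_-}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathbb O}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbb V}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\N}{\mathcal N}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
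\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fus}{fus}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The KLF theorem at every noncritical level]{Irregular conformal blocks and the Kazhdan--Lusztig--Finkelberg theorem at every noncritical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra and $k$ any noncritical level. We construct, in the same way for all Lie types, a braided tensor functor from the Kazhdan--Lusztig category of the universal affine vertex operator algebra of level $k$ to the representation category of Lusztig's quantum group. If $k+h^\vee$ is not a positive rational number, the functor is an equivalence, with no lower bound on the order of the root of unity. If $k+h^\vee$ is a positive rational number, the projective objects are exactly the rigid ones, and the functor identifies them with the tilting modules. This was known for $\mathfrak{sl}_2$.

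We deduce that at every level of the second kind, admissible or not, the finitely generated ordinary modules of the simple affine vertex operator algebra form the semisimplification of the tilting category. At positive integer levels this is the Kazhdan--Lusztig--Finkelberg theorem for the Huang--Lepowsky structure in all types, including $E$ and $F$. The proof uses neither negative levels nor the Verlinde formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical background of the equivalence}
Let $\g$ be a complex simple Lie algebra with dual Coxeter number $h^\vee$ and lacing number $d$. We normalize the invariant form so that long roots have square length $2$. To a level $k\neq -h^\vee$ we attach
$$\kappa=k+h^\vee,\qquad q=e^{\pi\ii/d\kappa}.$$
Let $V^k$ be the universal affine vertex operator algebra of level $k$, and $L_k$ its simple quotient.

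Drinfeld \cite{Dr} identified the tensor category defined by the Knizhnik--Zamolodchikov (KZ) equations with that of the quantum group for a formal parameter. Kazhdan and Lusztig \cite{KL} obtained an equivalence for $\kappa\notin\Q_{\geq0}$. At rational $\kappa$ their theorem, and its extension to non-simply laced types in \cite{Lu2}, require in general a lower bound on the numerator of $\kappa$. Finkelberg \cite{Fi} passed from $-\kappa$ to $\kappa$ and, with the help of the Verlinde formula, treated the positive integer levels apart from some low ones.

Ciamprone, Giannone and Pinzari \cite{CGP}, \cite{Pi} avoid the negative levels by means of weak quasi-Hopf algebras. For a positive integer $k$ they transport the structure of the quantum group fusion category to the modules of $L_k$. They identify the result with the Huang--Lepowsky structure \cite{HL} in types $A$, $B$, $C$, $D$, $G_2$. The restriction on the type comes from their use of the braid group to generate centralizer algebras.

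Creutzig, Huang and Yang \cite{CHY} conjectured that the equivalence persists at admissible levels. Liu and Wang \cite{LW} have recently proved this in types $ADE$, by way of the negative level and a type by type choice of generators. In the other types they assume the Kazhdan--Lusztig equivalence at the opposite level, and announce a proof of it in a companion paper. On the negative side, rigidity can now be obtained from the general criteria of Etingof and Penneys \cite{EP} and of McRae \cite{Mc}.

The results just recalled for $\kappa>0$ concern a semisimple quotient. The category of $V^k$-modules itself, which in general is neither semisimple nor rigid, was determined for $\g=\mathfrak{sl}_2$ by McRae and Yang \cite{MY}. They identified its projective objects with the tilting modules, using the Temperley--Lieb category. For general $\g$, there are comparisons obtained by duality with the negative level, of linear or derived categories: see \cite{So}, \cite{Co}, and the discussion of Gaitsgory's work in \cite{MY}.

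\subsection{The method}
As in \cite{CGP}, we look for a fibre functor. Instead of the lowest energy subspace, we use coinvariants with respect to a regular semisimple character of $t^{-1}\g[t^{-1}]$. This amounts to placing an irregular singularity at infinity, as in \cite{FFT}, \cite{Fe}, and it replaces the KZ equations by the dynamical KZ equations of \cite{FMTV}. When the points move apart, the solutions have canonical asymptotics for \emph{every} value of $\kappa$. These make the functor a tensor functor, with the braiding given by a Stokes matrix.

The idea of obtaining the quantum group from these equations is due to Toledano Laredo \cite{TL}, who worked with a formal parameter; see also \cite{TLX} and \cite{Xu}. Here we construct the tensor structure on the vertex algebraic category at resonant levels. We then prove two further facts: the functor is faithful on modules with a Weyl filtration, and its values carry the divided powers of Lusztig. The Steinberg module then allows us to determine its image.

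\subsection{The problems addressed in this paper}

\begin{problem}\label{P1} (Huang \cite[Problem 4.4]{Hu1})
{\it Construct the equivalence at all positive integer levels directly, without the theorem of Kazhdan and Lusztig.}
\end{problem}

\begin{problem}\label{P2} (McRae and Yang \cite[Sect.~1]{MY})
{\it For general $\g$ and $\kappa\in\Q_{>0}$, how are rigid and projective $V^k$-modules related? Do the projective ones form the tilting category? Is there an exact, essentially surjective tensor functor to the quantum group category?}
\end{problem}

\begin{problem}\label{P3} (cf.\ \cite[Conjecture 1.3]{CHY} for admissible levels)
{\it Determine the tensor category of ordinary $L_k$-modules for all $\kappa\in\Q_{>0}$.}
\end{problem}

\section{Main results}

Let $\KL^k$ be the category of finitely generated grading-restricted generalized $V^k$-modules. These are the $C_1$-cofinite ones. By a theorem of Huang \cite{Hu2}, the construction of \cite{HLZ} makes $\KL^k$ a braided monoidal category with twist $e^{2\pi\ii L_0}$. For a dominant integral weight $\lambda$, let $\V(\lambda)$ be the Weyl module and $L(\lambda)$ its simple quotient.

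Let $\Rep(U_q)$ be the ribbon category of finite dimensional weight modules over Lusztig's divided power quantum group. The Cartan part of its $R$-matrix is $e^{\pi\ii(\lambda,\lambda')/\kappa}$. We write $\Delta_q(\lambda)$, $\nabla_q(\lambda)$, $T_q(\lambda)$ for the Weyl, dual Weyl and indecomposable tilting modules, and $\Tilt(U_q)$ for the subcategory of tilting modules.

\subsection{The universal affine vertex operator algebra}

\begin{thm}\label{main}
For every simple $\g$ and every $\kappa\neq0$ there is a braided tensor functor
$$\F:\KL^k\longrightarrow\Rep(U_q),$$
compatible with the twists, which has the following properties.
\begin{itemize}
\item[(a)] If $\kappa\notin\Q_{>0}$, then $\F$ is an equivalence and $\F(\V(\lambda))\simeq\Delta_q(\lambda)$.
\item[(b)] If $\kappa\in\Q_{>0}$, then $\KL^k$ has enough projectives, and an object is projective if and only if it is rigid. The functor $\F$ restricts to a ribbon equivalence
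$$\mathrm{Proj}(\KL^k)\simeq\Tilt(U_q),$$
which takes the projective cover of $L(\lambda)$ to $T_q(\lambda)$. Moreover $\F$ is exact and essentially surjective, and $\F(\V(\lambda))\simeq\nabla_q(\lambda)$.
\end{itemize}
\end{thm}

\subsection{The simple affine vertex operator algebra}
Let $\KL_k\subset\KL^k$ be the category of those objects which are $L_k$-modules, with its own tensor structure and with unit $L_k$. Let $\overline{\Tilt}(U_q)$ be the quotient of $\Tilt(U_q)$ by the negligible morphisms.

\begin{thm}\label{simple}
For every simple $\g$ and every $\kappa\in\Q_{>0}$, the category $\KL_k$ is semisimple and rigid, and there is a ribbon equivalence
$$\KL_k\simeq\overline{\Tilt}(U_q),\qquad L(\lambda)\mapsto T_q(\lambda).$$
In particular, $L(\lambda)$ is an $L_k$-module if and only if $T_q(\lambda)$ has nonzero quantum dimension.
\end{thm}

For a positive integer $k$ and $\ell=d(k+h^\vee)$, the two sides are the categories denoted by $\Rep_{\rm HL}(V_{\g_k})$ and $\mathcal C(\g,q,\ell)$ in \cite{CGP}.

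\begin{cor}\label{integer}
For every simple $\g$ and every positive integer $k$, the Huang--Lepowsky category $\Rep_{\rm HL}(V_{\g_k})$ is ribbon equivalent to $\mathcal C(\g,q,\ell)$.
\end{cor}

\begin{rem}
These statements solve Problems \ref{P1}--\ref{P3}. To our knowledge, Theorem \ref{main}(b) is new for every $\g\neq\mathfrak{sl}_2$. At admissible levels Theorem \ref{simple} gives the equivalences of \cite{LW} without any hypothesis on the negative level. At non-admissible levels we know of earlier descriptions of the tensor category only in particular cases, as in \cite{CY}. Theorem \ref{main}(a) removes the bounds of \cite{KL} and \cite{Lu2}; in view of \cite{Mc} and of the work announced in \cite{LW}, its main interest may be in the proof.
\end{rem}

\begin{rem}
We do not decide whether Weyl modules have finite length for $\kappa\in\Q_{>0}$, which is also asked in \cite{MY}. For this reason we work with finitely generated modules, and exactness refers to short exact sequences of such modules.
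\end{rem}

\section{Plan of the paper}
Sect.~\ref{prelim} contains preliminaries. In Sect.~\ref{fibre} we define $\F$ and prove faithfulness. Sects.~\ref{blocks} and \ref{tensor} are analytic, and give the tensor structure and the $R$-matrix. In Sect.~\ref{action} we construct the action of the quantum group. Theorems \ref{main} and \ref{simple} are proved in Sects.~\ref{proof1} and \ref{proof2}.

\section{Preliminaries on free modules, tensor products and quantum groups}\label{prelim}

We denote by $\alpha_i$, $\omega_i$ the simple roots and fundamental weights, and by $P$ the weight lattice. We identify $\h$ with $\h^*$ and put $c_\lambda=(\lambda,\lambda+2\rho)$. Let $x_a$, $x^a$ be dual bases of $\g$, let $\Omega=\sum x_a\otimes x^a$, and let $\Omega_0$ be its component in $\h\otimes\h$. We write $x(m)=x\otimes t^m$ and $\gm=t^{-1}\g[t^{-1}]$.

\subsection{Deformation of the level and free modules}\label{free}
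Put
$$\OO=\C[[\eps]],\qquad \K=\C((\eps)),\qquad \hbar_0=1/\kappa,\qquad \hbar=\hbar_0+\eps .$$
The letter $A$ stands for $\OO$ or a quotient $\OO/\eps^N$, and a bar denotes reduction modulo $\eps$. Affine Lie algebra modules over $A$ have level $\hbar^{-1}-h^\vee$, so that
\begin{equation}\label{sug}
L_{-1}=\hbar\sum_a\sum_{s\geq0}x_a(-s-1)x^a(s).
\end{equation}
We assume that they are finitely generated, and direct sums of finitely generated $A$-modules $X_{[r]}$, $r\in\C$, on which $L_0-r$ is nilpotent modulo $\eps$.

We call $X$ \emph{free} if $U(\gm)\otimes X_0\to X$ is bijective for some graded $\g$-stable $A$-submodule $X_0$ which is $A$-free of finite rank. Let $\A_A$ be the category of free modules. By the graded Nakayama lemma and complete reducibility for $\g$, it is closed under extensions, direct summands and kernels of surjections.

For $X\in\A_\OO$, the eigenvalues of $L_0$ on $X_\K=X\otimes_\OO\K$ lie in the sets $\hbar c_\lambda/2+\Z_{\geq0}$. Two numbers $\hbar c_\lambda/2$ never differ by a nonzero integer. Hence $X_\K$ is a direct sum of Weyl modules, and these are simple. The module $\Hom(X,Y)$ is an $\OO$-lattice in $\Hom(X_\K,Y_\K)$.

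For distinct points $z_1,\dots,z_n\in\C$, let $\g_z$ be the Lie algebra of $\g$-valued rational functions of $u$ which vanish at $\infty$ and have poles only at the $z_i$. It acts on $X_1\otimes_A\dots\otimes_AX_n$ by Laurent expansion at the $z_i$. If the $X_i$ are free, then
\begin{equation}\label{PBW}
U(\g_z)\otimes(X_{1,0}\otimes\dots\otimes X_{n,0})\longrightarrow X_1\otimes\dots\otimes X_n\quad\text{is bijective.}
\end{equation}
Indeed, filter the left side by pole order and the right side by degree. Then $\gr\g_z=\gm^{\oplus n}$, and the associated graded map is bijective.

\subsection{Tensor products}
The product $X\boxtimes Y$ carries a universal intertwining operator $\Y(w,z)w'$, whose coefficients span it. In \cite{HLZ} the braiding is defined by
\begin{equation}\label{braid}
c\big(\Y(w,z)w'\big)=e^{zL_{-1}}\Y(w',e^{\pi\ii}z)w .
\end{equation}
The associator $a:X\boxtimes(Y\boxtimes Z)\to(X\boxtimes Y)\boxtimes Z$ is defined by
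\begin{equation}\label{assoc}
\big\langle\psi,a\big(\Y(w_1,z_1)\Y(w_2,z_2)w_3\big)\big\rangle=\big\langle\psi,\Y(\Y(w_1,z_1-z_2)w_2,z_2)w_3\big\rangle
\end{equation}
for $\psi$ in the graded dual and $z_1>z_2>z_1-z_2>0$.

Since $V^k$ is generated by currents, an intertwining operator is the same as a map from $X\otimes Y$ to the completion $\prod_rW_{[r]}$ of the target which commutes with the centrally extended algebra $\g[u^{\pm1},(u-1)^{-1}]$. Here the algebra acts at $1$ and $0$ on the source, and by expansion at $\infty$ on the target; see \cite{HLZ}, \cite{Zh}. The operator is recovered by conjugating with $z^{L_0}$. This description and formula \eqref{braid} make sense over $\OO/\eps^N$. We shall use the associator only over $\C$.

The next lemma follows the construction in \cite{KL}.

\begin{lemma}\label{product}
Let $A=\OO/\eps^N$ and $X,Y\in\A_A$. Then $X\boxtimes Y$ exists and is free, with $(X\boxtimes Y)_0\simeq X_0\otimes Y_0$ as $\g$-modules. It commutes with reduction modulo powers of $\eps$.
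\end{lemma}

\begin{proof}
Take $z=(1,0)$. Let $I_p\subset X\otimes Y$ be spanned by the images of products of elements of $\g_z$ whose orders of vanishing at $\infty$ have sum at least $p$. By \eqref{PBW},
$$\widehat Z=\varprojlim\,(X\otimes Y)/I_p\quad\text{has layers}\quad I_p/I_{p+1}\simeq U(\gm)_p\otimes X_0\otimes Y_0 .$$
A function with a pole of order $m$ at $\infty$ maps $I_p$ into $I_{p-m}$. So the central extension of $\g((u^{-1}))$ acts on $\widehat Z$, and the Sugawara sum for $L_0$ converges and preserves the filtration.

On the $p$-th layer $L_0$ acts as $p$ plus its action on $I_0/I_1$. Therefore $\widehat Z$ is the product of the generalized eigenspaces of $L_0$, which are finite dimensional. Their direct sum $Z$ is freely generated by a graded $\g$-equivariant lift of $I_0/I_1$.

An equivariant map from $X\otimes Y$ to the completion of a module $W$ is continuous, because $W$ is bounded below. It extends uniquely to $\widehat Z$, commutes with $L_0$, and so restricts to a map $Z\to W$. Thus $Z=X\boxtimes Y$.
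\end{proof}

Over $\OO$ we define $\boxtimes$, and all the operators constructed below, by passing to the limit in $N$.

\subsection{Quantum groups}\label{qg}
Put $q_i=e^{\pi\ii\hbar(\alpha_i,\alpha_i)/2}$. Let $K_\beta$ act on weight $\lambda$ by $e^{\pi\ii\hbar(\beta,\lambda)}$, and write $K_i=K_{\alpha_i}$. As in \cite{CP}, the coproduct is
\begin{equation}\label{coprod}
\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i .
\end{equation}
The universal $R$-matrix is $e^{\pi\ii\hbar\Omega_0}\sum_{\beta\geq0}\Theta_\beta$, where $\Theta_\beta$ has weight $(\beta,-\beta)$ and
\begin{equation}\label{theta}
\Theta_{p\alpha_i}=q_i^{p(p-1)/2}(q_i-q_i^{-1})^p\,\frac{E_i^p\otimes F_i^p}{[p]_{q_i}!}.
\end{equation}
The twist acts on a highest weight module by $e^{\pi\ii\hbar c_\lambda}$. A \emph{lattice} is a $P$-graded module over the divided power algebra over $\OO$ which is $\OO$-free of finite rank. Over $\K$ the category of finite dimensional weight modules is semisimple, and the simple objects have the Weyl characters.

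We use the following facts, which hold for roots of unity of every order.

\smallskip
\noindent(Q1) Over $\OO$ and over $\C$, the group $\Ext^j(\Delta_q(\lambda),\nabla_q(\nu))$ is free of rank one for $j=0$, $\lambda=\nu$, and vanishes otherwise. A lattice has a $\nabla$-filtration if and only if $\Ext^1(\Delta_q(\lambda),-)$ vanishes on it for all $\lambda$, and dually. Moreover $\Ext^1(\Delta_q(\lambda),\Delta_q(\nu))=0$ unless $\nu>\lambda$, and dually.

Homomorphisms from $\Delta$-filtered to $\nabla$-filtered lattices commute with reduction. Tilting modules lift to tilting lattices, which are determined by their characters and are closed under tensor products. Every $\nabla$-filtered lattice is a quotient of a tilting lattice with $\nabla$-filtered kernel. See \cite{APW}, \cite{An}, \cite{RH}, \cite{Pa} and \cite[Ch.~B, E, H]{Ja}.

\smallskip
\noindent(Q2) Let $q$ be a root of unity, let $\ell_i$ be the order of $q_i^2$ modulo $\eps$, and put $\sigma=\sum(\ell_i-1)\omega_i$. The Steinberg module $\Delta_q(\sigma)$ is simple, projective and injective in $\Rep(U_q)$ \cite{Ne}.

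\smallskip
Let $\St$ be the corresponding lattice. For every lattice $M$, (Q2) and the Nakayama lemma show that $\St\otimes M$ has no extensions with any lattice in either order. In particular it is tilting. The lattice $M$ is both a quotient and a saturated sublattice of $\St\otimes\St^*\otimes M$.

\section{The fibre functor and its faithfulness}\label{fibre}

Fix a real dominant $\mu_0\in\h$ with $(\mu_0,\beta)\neq0$ for all $\beta\in P\setminus\{0\}$, and put $\mu=\ii\mu_0$. Define a character of $\gm$ and a functor by
$$\chi(x(-m))=\delta_{m,1}\hbar^{-1}(\mu,x),\qquad \F(X)=X\Big/\sum_{\xi\in\gm}(\xi-\chi(\xi))X .$$
The functor $\F$ is right exact, and $\F(X)$ is graded by the weights of $\h$. If $X$ is free, then $X_0\to\F(X)$ is bijective. So $\F$ is exact on $\A_A$.

The next result is close to a theorem of Arakawa, Jiang and Moreau \cite{AJM} on singular vectors of $V^k$. Our proof degenerates the affine algebra to free fields; compare the irregular Wakimoto modules of \cite{Fe}.

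\begin{prop}\label{faithful}
Let $A=\C$, let $X$ be free and let $I\subset X$ be a nonzero submodule. Then the image of $I$ in $\F(X)$ is nonzero. Hence $\F$ is faithful on $\A_\C$.
\end{prop}

\begin{proof}
Choose root vectors with $(x_\alpha,x_{-\alpha})=1$. For $h\in\h$ put $\tilde h(r)=h(r)-\delta_{r,-1}\kappa(\mu,h)$. Give $x_\alpha(r)$ the degree $-r-\frac12$ and $\tilde h(r)$ the degree $-r$.

Let $X^p$ be spanned by the images of products of generators of positive degree whose total degree is at least $p$. Then $X/X^{1/2}=\F(X)$, and $\bigcap_pX^p=0$ because $X$ is free. The commutation relations show that a generator of degree $e$ maps $X^p$ into $X^{p+e}$. On $\gr X$ they become
\begin{gather*}
[x_\alpha(r),x_\beta(s)]=\delta_{\alpha+\beta,0}\,\delta_{r+s,-1}\,\kappa(\mu,\alpha),\\
[\tilde h(r),x_\alpha(s)]=\alpha(h)x_\alpha(r+s),\qquad [\tilde h(r),\tilde h'(s)]=kr\,\delta_{r+s,0}(h,h').
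\end{gather*}
Thus each pair of roots $\pm\alpha$ gives a $\beta\gamma$-system. With the factors of negative degree ordered to the right, put
$$j_h(r)=-\sum_{\alpha>0}\frac{\alpha(h)}{\kappa(\mu,\alpha)}\sum_s:\!x_\alpha(s)x_{-\alpha}(r-1-s)\!:\,.$$
Then $[j_h(r),x_\alpha(s)]=\alpha(h)x_\alpha(r+s)$, and
$$[j_h(r),j_{h'}(s)]=-r\delta_{r+s,0}\sum_{\alpha>0}\alpha(h)\alpha(h')=-h^\vee r\delta_{r+s,0}(h,h').$$
So the operators $b_h(r)=\tilde h(r)-j_h(r)$ commute with all $x_\alpha(s)$, and satisfy
$$[b_h(r),b_{h'}(s)]=\kappa r\delta_{r+s,0}(h,h').$$

Since $\kappa\neq0$, the $x_\alpha(r)$ and the $b_h(r)$ with $r\ne0$ form a nondegenerate Heisenberg algebra. As $\gr X$ is bounded below, it is the tensor product of the Fock module with the space of vacuum vectors. For $r<0$, every term of $j_h(r)$ begins with a factor of positive degree. Hence $\gr^{>0}X$ is spanned by the images of the creation operators, and all vacuum vectors have degree $0$.

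With the induced filtration, $\gr I$ is a nonzero graded submodule of $\gr X$. Its lowest component consists of vacuum vectors. Therefore $\gr^0I\neq0$, as required.
\end{proof}

\section{Irregular conformal blocks, canonical solutions and the Stokes matrix}\label{blocks}

In this section and the next, $A=\OO/\eps^N$ and the modules are free. For two points we also allow one module to be induced from a weight $\g$-module $N$ with finite dimensional weight spaces. For that module $X_0=\F(X)=A\otimes N$, and we work in a fixed total weight.

\subsection{The connection}
Extend $\chi$ to $\g_z$ by $\chi(x\otimes f)=\hbar^{-1}(\mu,x)\lim_{u\to\infty}uf(u)$. A \emph{block} at $z$ is an $A$-linear functional $\varphi$ on $X_1\otimes\dots\otimes X_n$ such that $\varphi(\xi w)=\chi(\xi)\varphi(w)$ for $\xi\in\g_z$. Explicitly,
\begin{equation}\label{red}
\varphi(x(-m)^{(i)}w)=\chi(x(-m))\varphi(w)-\sum_{j\neq i}\sum_{r\geq0}\binom{-m}{r}\frac{\varphi(x(r)^{(j)}w)}{(z_j-z_i)^{m+r}} .
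\end{equation}
By \eqref{PBW}, blocks are identified with functionals on $\bigotimes X_{i,0}$. Iterating \eqref{red} expresses any $\varphi(w)$ through this restriction, with coefficients polynomial in the $(z_a-z_b)^{-1}$. The constant terms give the projection of $w$ to $\bigotimes\F(X_i)$.

The identity $[L_{-1},x\otimes f]=-x\otimes f'$ shows that the equations $\partial_i\varphi(w)=\varphi(L_{-1}^{(i)}w)$ define a flat connection on the bundle of blocks. By \eqref{sug} and \eqref{red} they read
\begin{equation}\label{conn}
\partial_i\varphi(w)=\varphi(\mu^{(i)}w)+\hbar\sum_{j\neq i}\sum_{r,s\geq0}\frac{(-1)^s\binom{r+s}{r}}{(z_i-z_j)^{r+s+1}}\sum_a\varphi\big(x^a(s)^{(i)}x_a(r)^{(j)}w\big).
\end{equation}
The term $r=s=0$ is $\hbar\Omega^{(ij)}/(z_i-z_j)$, and it preserves $\bigotimes X_{i,0}$. For modules induced from $\g$-modules there are no other terms on this subspace.

Summing over $i$ shows that a translation by $a$ multiplies a flat section of total weight $\lambda$ by $e^{a(\mu,\lambda)}$. For $n=1$ we identify flat sections with $\F(X)^*$ by their value at $0$.

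\subsection{Canonical solutions}
Put $u_j=z_j-z_{j+1}$ and $y=\min_j\re u_j$. A \emph{tube} is a region $y>y_0\geq1$. For a sequence of weights $\lambda=(\lambda_1,\dots,\lambda_n)$, set
$$D_\lambda(z)=e^{\sum_iz_i(\mu,\lambda_i)}\prod_{i<j}(z_i-z_j)^{\hbar(\lambda_i,\lambda_j)},$$
with principal branches.

\begin{prop}\label{canon}
For each functional $\xi$ on $\bigotimes\F(X_i)[\lambda_i]$ there is a unique flat section $\Psi_\xi$ of total weight $\sum\lambda_i$ such that
$$D_\lambda^{-1}\Psi_\xi(w)\quad\text{is bounded on a tube and tends to $\xi(w)$ as $y\to\infty$}$$
for every $w$. The map $\xi\mapsto\Psi_\xi$ extends to an isomorphism from $(\bigotimes\F(X_i))^*$ onto the space of flat sections, natural in the $X_i$. If the terms of \eqref{conn} other than the first depend holomorphically on parameters, so does $\Psi_\xi$.
\end{prop}

\begin{proof}
Fix the total weight and put $z_n=0$. The connection is a system $d\varphi=\mathsf A\varphi$ on a finite dimensional space $\bigoplus_\lambda E_\lambda$. Let $D=\bigoplus D_\lambda$, and write $\mathsf A^0=dD\,D^{-1}$. Let $\Lambda=\sum\Lambda_jdu_j$ be the constant part of $\mathsf A^0$, so that $\Lambda_j$ acts on $E_\lambda$ as $(\mu,\lambda_1+\dots+\lambda_j)$.

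By \eqref{conn}, the forms $\mathsf A-\Lambda$ and $\mathsf A^0-\Lambda$ are $O(y^{-1})$, and the diagonal blocks of $\mathsf A-\mathsf A^0$ are $O(y^{-2})$. For an $A$-linear matrix $H$ put $\N(H)=(\mathsf A-\Lambda)H-H(\mathsf A^0-\Lambda)$. Then
\begin{equation}\label{est}
|\N(H)|\leq Cy^{-1}|H|,\qquad|\N(H)^{\rm diag}|\leq C\big(y^{-2}|H^{\rm diag}|+y^{-1}|H^{\rm off}|\big).
\end{equation}
The matrix $HD$ is a solution if and only if the form $\Gamma=dH-[\Lambda,H]-\N(H)$ vanishes.

For each block $(\lambda,\lambda')$ we choose a constant vector field $\zeta$, and let $c$ be the scalar by which $[\Lambda(\zeta),-]$ acts on the block. If $\lambda\neq\lambda'$, the choice of $\mu$ allows us to take $\zeta=\pm\ii\,\partial/\partial u_j$ with $c>0$; then $y$ is constant along $\zeta$. If $\lambda=\lambda'$, take $\zeta=\sum_j\partial/\partial u_j$; then $c=0$ and $y$ increases at unit speed. Consider the equations
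\begin{equation}\label{int}
H_{\lambda\lambda'}(u)=\delta_{\lambda\lambda'}-\int_0^\infty e^{-cs}\,\N(H)(\zeta)_{\lambda\lambda'}(u+s\zeta)\,ds .
\end{equation}
On bounded holomorphic matrices on the tube $y>y_0$ we use the norm
$$\|H\|=\sup\big(|H^{\rm diag}|+y^{1/2}|H^{\rm off}|\big).$$
By \eqref{est}, the integral operator has norm $O(y_0^{-1/2})$. For large $y_0$ there is thus a unique solution, holomorphic in any parameters. Inserting it in \eqref{int}, first off the diagonal and then on it, gives $H=1+O(y^{-1})$.

By construction $\Gamma(\zeta)_{\lambda\lambda'}=0$ in every block. Flatness of $\mathsf A$ and $\mathsf A^0$ then gives, for every constant vector field $\eta$,
$$(\partial_\zeta-c)\,\Gamma(\eta)_{\lambda\lambda'}=\big(\N(\Gamma(\eta))(\zeta)-\N(\Gamma(\zeta))(\eta)\big)_{\lambda\lambda'} .$$
The Cauchy estimates give $\Gamma=O(y^{-1})$ for $y>y_0+1$. So $\Gamma(\eta)$ is recovered from the right hand side by the integral in \eqref{int}. On this smaller tube we obtain $\|\Gamma\|\leq C'y_0^{-1/2}\|\Gamma\|$, whence $\Gamma=0$ for large $y_0$.

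Put $\Psi_\xi=HD\xi$. Its asymptotics on arbitrary $w$ follow from \eqref{red}. For $\lambda'\neq\lambda$, the ratio $D_{\lambda'}/D_\lambda$ grows exponentially in some imaginary direction. Since $H^{-1}$ is bounded, $D_\lambda^{-1}HD\eta$ can be bounded on a tube only if $\eta\in E_\lambda$. This proves uniqueness, and naturality follows.
\end{proof}

\subsection{The Stokes matrix}
Take a flat section $\Psi_\xi$ for the ordered pair $(Y,X)$. Continue it along the counterclockwise half turn of the two points, to the tube of the ordered pair $(X,Y)$. The result has the form $\Psi_{\xi\circ\Sigma\circ\R}$, where $\Sigma$ is the flip. This defines a natural automorphism $\R=\R_{X,Y}$ of $\F(X)\otimes\F(Y)$ which commutes with $\h$.

\begin{lemma}\label{triang}
If $x$ and $x'$ have weights $\lambda$ and $\lambda'$, then $\R(x\otimes x')-e^{\pi\ii\hbar(\lambda,\lambda')}x\otimes x'$ is a sum of terms of weights $(\lambda+\beta,\lambda'-\beta)$ with $(\mu_0,\beta)>0$.
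\end{lemma}

\begin{proof}
Place $X$ at $u$ and $Y$ at $0$. The half turn passes through $\im u<0$. There the canonical fundamental solution for $(Y,X)$ is $GDe^{\pi\ii\hbar\Omega_0}$, with $G=1+O(|\re u|^{-1})$ as $\re u\to-\infty$. By definition it equals $HD\R^t$.

We have $G'=[\Lambda_1,G]+O(|u|^{-1}|G|)$, and conjugation by $e^{s\Lambda_1}$ is an isometry for real $s$. Fix a large $y$ and carry $G$ horizontally from $\re u=-y$ to $\re u=y$. On the latter line we find
$$D\,\R^te^{-\pi\ii\hbar\Omega_0}D^{-1}=H^{-1}G=1+O(y^{-1})+o(1)\qquad\text{as }\im u\to-\infty .$$
On that line $|D_{(\lambda,\lambda')}|$ equals $e^{|\im u|(\mu_0,\lambda)}$ up to factors of polynomial growth. This gives the triangularity. Letting $y\to\infty$ gives the diagonal blocks.
\end{proof}

\section{Fusion of blocks and the tensor structure}\label{tensor}

In the next lemma $\mu$ may be replaced by $\tau\mu$ for any $\tau\in\C$.

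\begin{lemma}\label{fusion}
Let $\varphi$ be a flat section for $(\dots,X_j\boxtimes X_{j+1},\dots)$, with the product placed at $z_{j+1}$, and let $v=z_j-z_{j+1}$. The series
$$\fus_j(\varphi)(w_1\otimes\dots\otimes w_n)=\varphi(\dots\otimes\Y(w_j,v)w_{j+1}\otimes\cdots)$$
converges for $0<|v|<\min_{l\neq j,j+1}|z_l-z_{j+1}|$ to a flat section for $(X_1,\dots,X_n)$. The map $\fus_j$ is bijective. If $\varphi$ is holomorphic in $\tau$, the convergence is locally uniform in $\tau$.
\end{lemma}

\begin{proof}
The commutator, iterate and derivative formulas for $\Y$ say that the series satisfies \eqref{red} and \eqref{conn} formally in $v$. Its exponents lie in finitely many sets $r+\Z_{\geq0}$, and the powers of $\log v$ are bounded.

Let $e(w)$ be the sum of the conformal weights of $w_j$ and $w_{j+1}$. No step of \eqref{red} increases $e$, and a factor $v^{-p}$ occurs only when $e$ drops by $p$. Hence the system in $v$ for the unknowns $v^{e(w)}\varphi(w)$, with $w$ in a homogeneous basis of $\bigotimes X_{i,0}$, has at most a simple pole at $v=0$. It is holomorphic in the rest of the stated disc. Formal solutions of such a system converge, locally uniformly in holomorphic parameters.

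The map $\fus_j$ is injective because the coefficients of $\Y$ span $X_j\boxtimes X_{j+1}$. It is bijective by the equality of ranks in Lemma \ref{product}.
\end{proof}

We define a natural $\h$-linear isomorphism
$$J_{X,Y}:\F(X)\otimes\F(Y)\to\F(X\boxtimes Y)\qquad\text{by}\qquad\fus_1(\psi)=\Psi_{\psi\circ J},\quad\psi\in\F(X\boxtimes Y)^* .$$

\begin{lemma}\label{compat}
For three modules, $\fus_2\Psi_\xi=\Psi_{\xi\circ(1\otimes J)}$ and $\fus_1\Psi_\xi=\Psi_{\xi\circ(J\otimes1)}$.
\end{lemma}

\begin{proof}
We prove the first identity; the second is symmetric. We may assume that $\eta=\xi\circ(1\otimes J)$ has a single weight $(\lambda_1,\lambda_2,\lambda_3)$. Put $z=(z_1,v,0)$ and
$$g(z_1,v)=D_{(\lambda_1,\lambda_2+\lambda_3)}(z_1,0)^{-1}\,\Psi_\eta(z).$$
For fixed $v$ with large real part, $g$ is bounded as $\re z_1\to+\infty$, uniformly in $\im z_1$. As $z_1\to\infty$, the system in $v$ converges, locally uniformly on $\C^\times$, to the system for $(X_2,X_3)$ tensored with $\F(X_1)^*$. Hence $g$ is locally bounded in $v$ on the universal cover of $\C^\times$, and its limit points solve the latter system.

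By the estimate $H=1+O(y^{-1})$, each limit point equals $D_{(\lambda_2,\lambda_3)}(v,0)(\eta+O(1/\re v))$ for large $\re v$. By uniqueness in Proposition \ref{canon} and the definition of $J$, it is $(1\otimes\fus_1)\xi$. Thus
$$g(z_1,v)\to(1\otimes\fus_1)\xi\qquad\text{as }\re z_1\to+\infty,$$
locally uniformly in $v$ and uniformly in $\im z_1$.

Write $\Psi_\eta=\fus_2\varphi$. Each coefficient of the expansion in $v$ and $\log v$ is a fixed linear combination of integrals over finitely many turns of a circle. So it passes to the limit. It follows that
$$D_{(\lambda_1,\lambda_2+\lambda_3)}^{-1}\varphi(w_1\otimes w)\to\xi(w_1\otimes w)$$
for every coefficient $w$ of $\Y$, hence for every $w$. Therefore $\varphi=\Psi_\xi$.
\end{proof}

\begin{prop}\label{monoidal}
Identify $\F(X\boxtimes Y)$ with $\F(X)\otimes\F(Y)$ by $J$.
\begin{itemize}
\item[(a)] $\F(c_{X,Y})=\Sigma\circ\R_{X,Y}$.
\item[(b)] $\R_{X,Y\boxtimes Z}=\R_{13}\R_{12}$ and $\R_{X\boxtimes Y,Z}=\R_{13}\R_{23}$.
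\item[(c)] For $A=\C$, the pair $(\F,J)$ is a tensor functor from $\A_\C$ to vector spaces.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{braid} and Taylor's formula, the continuation of $\fus_j(\varphi)$ along the half turn of $z_j$ and $z_{j+1}$ is $\fus_j(\varphi\circ c)$. For two points this is (a).

For three points, (a) and Lemma \ref{compat} show that the half turn of two neighbouring points acts on $\xi$ by $\Sigma\R$ in the corresponding factors. The half turn of one point with a close pair is the product of two such half turns, and it commutes with fusing the pair. Lemma \ref{compat} now gives (b).

For (c), let $W=(X\boxtimes Y)\boxtimes Z$ and $\psi\in\F(W)^*$. Grade $W$ by nonnegative integers, by shifting the conformal weight on each class modulo $\Z$. Let $\psi^\tau$ be $\tau^m\psi$ in degree $m$. It is a block for $\tau\mu$, and its Taylor coefficients in $\tau$ lie in the graded dual.

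By Lemma \ref{fusion}, the sections $\fus_2\fus_1(\psi^\tau\circ a)$ and $\fus_1\fus_1(\psi^\tau)$ are entire in $\tau$, and their Taylor coefficients may be computed termwise. These coefficients agree by \eqref{assoc}. Setting $\tau=1$ and applying Lemma \ref{compat}, we get
$$\F(a)\circ J\circ(1\otimes J)=J\circ(J\otimes1).$$
Finally $\F(V^k)=\C$, and the unit axioms follow from $Y(\mathbf 1,z)=1$ and $Y(w,z)\mathbf 1=e^{zL_{-1}}w$.
\end{proof}

\section{The action of the quantum group and its divided powers}\label{action}

We now work over $\OO$. As in \cite{FRT}, the generators will be matrix coefficients of $\R$.

\subsection{The action over $\K$}
Let $W_i=\V(\omega_i)$. Let $v_i\in\F(W_i)$ be a highest weight vector and $v_i'=f_iv_i$, where $e_i,f_i$ are the Chevalley generators of $\g$. All other weights of $\F(W_i)$ are below $\omega_i-\alpha_i$. Using Lemma \ref{triang}, we define natural operators $\tilde E_i$, $\tilde F_i$ of weights $\pm\alpha_i$ on $\F(X)$ by
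\begin{equation}\label{EF}
\begin{aligned}
\R_{X,W_i}(x\otimes v_i)&=K_{\omega_i}x\otimes v_i+K_{\omega_i-\alpha_i}\tilde E_ix\otimes v_i'+\cdots,\\
\R_{W_i,X}(v_i'\otimes x)&=v_i'\otimes K_{\omega_i-\alpha_i}x+v_i\otimes K_{\omega_i}\tilde F_ix ,
\end{aligned}
\end{equation}
where the dots involve lower weights of $\F(W_i)$.

\begin{prop}\label{generic}
The operators $E_i=\tilde E_i/(q_i-q_i^{-1})$ and $F_i=\tilde F_i/(q_i-q_i^{-1})$ make $\F(X)_\K$ a module over the quantum group, naturally in $X\in\A_\OO$. The module $\F(\V(\lambda))_\K$ is simple of highest weight $\lambda$. The map $J$ is a module map, $\R$ is the universal $R$-matrix, and $\F(e^{2\pi\ii L_0})$ is the twist.
\end{prop}

\begin{proof}
Take the coefficient between $v_i$ and $v_i'$ in Proposition \ref{monoidal}(b). By triangularity, only $v_i$ and $v_i'$ occur as intermediate vectors. This shows that $\tilde E_i$ and $\tilde F_i$ act on tensor products by \eqref{coprod}.

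By naturality they commute with $\F(c)$, so $\R\Delta(\tilde E_i)=\Delta^{\rm op}(\tilde E_i)\R$. For reasons of weight, $\tilde E_iv_j'=\delta_{ij}a_iv_j$ for some $a_i\in\OO$. Apply the preceding identity to $v_j'\otimes x$ and take the coefficient of $v_j$. The result is
$$K_{\omega_j}\big(\delta_{ij}a_iK_i+\tilde F_j\tilde E_i\big)x=K_{\omega_j}\big(\tilde E_i\tilde F_j+\delta_{ij}a_iK_i^{-1}\big)x,$$
that is, $[\tilde E_i,\tilde F_j]=\delta_{ij}a_i(K_i-K_i^{-1})$.

Suppose that $a_i=0$. Then $\R_{W_i,W_i}$ is scalar on the two dimensional weight space $2\omega_i-\alpha_i$, and so is the monodromy of \eqref{conn} around $u=0$. But the two eigenvalues of $\Omega$ on this space differ by $(\alpha_i,\alpha_i)$. The eigenvalues of the monodromy therefore have ratio $q_i^4\neq1$ in $\K$. Hence $a_i\neq0$.

So $\tilde E_i/a_i$ and $F_i$ satisfy the defining relations of the quantum group, except possibly the Serre relations. The algebra defined without the Serre relations has the same simple highest weight modules as the quantum group. The simple module of highest weight $\lambda$ is a subquotient of $\F(\V(\lambda))_\K$ and has the same dimension, so the two coincide. Since every $X_\K$ is a sum of Weyl modules, the Serre relations hold on all $\F(X)_\K$.

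Both $\R$ and the universal $R$-matrix intertwine $\Delta$ with $\Delta^{\rm op}$. On a tensor product of simple modules, both act by $e^{\pi\ii\hbar\Omega_0}$ on the vectors $x\otimes w$ with $w$ of highest weight. These vectors generate the tensor product, so the two operators agree. Comparing \eqref{EF} with \eqref{theta} now gives $a_i=q_i-q_i^{-1}$. Finally, $e^{2\pi\ii L_0}$ acts on $\V(\lambda)$ by $e^{\pi\ii\hbar c_\lambda}$.
\end{proof}

\subsection{Integrality}
The Stokes matrices of finite dimensional modules do not detect the divided powers at a root of unity. We therefore use an auxiliary infinite dimensional module, of the kind used by Mathieu \cite{Ma}.

\begin{prop}\label{integral}
For $X\in\A_\OO$, the submodule $\F(X)\subset\F(X)_\K$ is stable under all $E_i^{(p)}$ and $F_i^{(p)}$. Thus it is a lattice.
\end{prop}

\begin{proof}
Fix $i$. Let $\nu\in\h^*$, $s\in\C$, and $\nu_i=\langle\nu,\alpha_i^\vee\rangle$. Consider the module over the minimal parabolic subalgebra of type $i$ with basis $n_m$, $m\in\Z$, in which $n_m$ has weight $\nu-(s+m)\alpha_i$, the nilradical acts by zero, and
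$$f_in_m=n_{m+1},\qquad e_in_m=(s+m)(\nu_i-s-m+1)n_{m-1}.$$
Let $N=N(\nu,s)$ be the induced $\g$-module. Its weight spaces are finite dimensional. In a PBW basis, $\g$ acts by matrices which are polynomial in $(\nu,s)$.

Fix finitely many weight spaces of $N$, labelled relative to $\nu-s\alpha_i$. Let $s$ be a large integer, and then let $\nu$ be a sufficiently dominant integral weight. These weight spaces, with the action of $\g$ between them, then coincide with those of the finite dimensional simple module of highest weight $\nu$. Such pairs $(\nu,s)$ are Zariski dense.

For a finite dimensional $\g$-module $V$, write $\R_{V,N}$ and $\R_{N,V}$ for the Stokes matrices of the modules induced from $V$ and $N$. On each weight space they come from the system $\Lambda_1+\hbar\Omega/u$, where up to a scalar $\Lambda_1$ does not depend on $(\nu,s)$. By Proposition \ref{canon} they are entire functions of the matrix $\hbar\Omega$. So their entries are entire in $\hbar$, and the Taylor coefficients at $\hbar=0$ are polynomials in $(\nu,s)$. The matrices over $\OO$ are the Taylor expansions at $\hbar_0$.

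Define $\tilde E_i$, $\tilde F_i$ on $N$ by \eqref{EF}. We claim that
\begin{equation}\label{string}
\tilde E_i\tilde F_in_m=(q_i^{s+m+1}-q_i^{-s-m-1})(q_i^{\nu_i-s-m}-q_i^{-\nu_i+s+m})\,n_m .
\end{equation}
We also claim that the components of $\R_{V,N}(x\otimes n_0)$ along $n_p$ and of $\R_{N,V}(n_0\otimes x)$ along $n_{-p}$ are, respectively,
\begin{equation}\label{comp}
q_i^{p(p-1)/2}e^{\pi\ii\hbar\Omega_0}\big(E_i^{(p)}x\otimes\tilde F_i^pn_0\big),\qquad q_i^{p(p-1)/2}e^{\pi\ii\hbar\Omega_0}\big(\tilde E_i^pn_0\otimes F_i^{(p)}x\big).
\end{equation}
Multiply \eqref{comp} by $(q_i-q_i^{-1})^p[p]_{q_i}!$. Then each claim is an identity between entire functions of $\hbar$ whose Taylor coefficients at $0$ are polynomial in $(\nu,s)$, and it involves finitely many weight spaces. For the Zariski dense set of pairs above, it holds as an expansion at $\hbar_0$ by Proposition \ref{generic} and \eqref{theta}, hence for all $\hbar$. So it holds for all $(\nu,s)$.

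As $\hbar_0\neq0$, we can choose $(\nu,s)$ so that the scalar in \eqref{string} is nonzero at $\hbar_0$ for every $m$. The coefficients of $\tilde E_i$ and $\tilde F_i$ between consecutive $n_m$ lie in $\OO$ and their product is a unit. Hence they are units.

Now let $X\in\A_\OO$. The operators $\R_{X,N}$ and $\R_{N,X}$ are defined over $\OO$ and are natural in $X$. Since $X_\K$ is a sum of Weyl modules, \eqref{comp} holds for $x\in\F(X)$. It follows that $E_i^{(p)}x$ and $F_i^{(p)}x$ lie in $\F(X)$.
\end{proof}

\begin{cor}\label{full}
The functor $\F$ from $\A_\OO$ to lattices is fully faithful.
\end{cor}

\begin{proof}
It is fully faithful over $\K$. So any map of lattices $\F(X)\to\F(Y)$ has the form $\eps^{-m}\F(f)$ with $f\in\Hom(X,Y)$. Choose $m\geq0$ minimal. If $m>0$, then $\F(\bar f)=0$, so $\bar f=0$ by Proposition \ref{faithful}. Then $f$ is divisible by $\eps$, which contradicts minimality.
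\end{proof}

\section{The image of the fibre functor and the proof of Theorem \ref{main}}\label{proof1}

Suppose first that $\kappa\notin\Q$. The eigenvalue argument of Subsect.~\ref{free} then applies over $\C$, so every object of $\KL^k$ is a sum of simple Weyl modules. The category $\Rep(U_q)$ is semisimple as well, and the reduction of $\F(\V(\lambda))$ is the simple module of highest weight $\lambda$. In this case the theorem follows from Propositions \ref{monoidal}, \ref{generic} and \ref{integral}.

From now on $\kappa\in\Q\setminus\{0\}$.

\subsection{An equivalence over $\OO$}
Let $Z(\lambda)$ be the lattice $\nabla_q(\lambda)$ if $\kappa>0$, and the lattice $\Delta_q(\lambda)$ if $\kappa<0$. Let $\mathcal C$ be the category of lattices with a filtration by the $Z(\lambda)$. A surjection in $\mathcal C$ is called \emph{admissible} if its kernel lies in $\mathcal C$.

\begin{prop}\label{equivO}
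We have $\F(\V(\lambda))\simeq Z(\lambda)$, and $\F:\A_\OO\to\mathcal C$ is an equivalence. A morphism $f$ is surjective if and only if $\F(f)$ is an admissible surjection.
\end{prop}

\begin{proof}
Put $h_\lambda=\hbar_0c_\lambda/2$. For $X\in\A_\OO$, let $X^{\leq a}$ be the submodule generated by the $X_{[r]}$ with $r\leq a$. The layer $\gr_aX$ is induced from $X_{0,[a]}$, so it is a direct sum of modules $\V(\lambda)$ with $h_\lambda=a$.

For a lattice $M$, let $M^{\leq a}$ be its intersection with the sum of the isotypic components of $M_\K$ with $h_\lambda\leq a$. Since $\F$ is exact on free modules, $\F(\gr_aX)=\gr_a\F(X)$.

By (Q1), $\Ext^1(Z(\lambda),Z(\nu))=0$ unless $h_\nu<h_\lambda$. So for $M\in\mathcal C$ the layer $\gr_aM$ is a direct sum of lattices $Z(\lambda)$. Their multiplicity modules are $\Hom(\Delta_q(\lambda),M)$ if $\kappa>0$, and $\Hom(M,\nabla_q(\lambda))^*$ if $\kappa<0$. In particular $\gr_a$ is exact on $\mathcal C$.

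The Steinberg module is simple modulo $\eps$, so all lattices in $\St_\K$ are proportional. Hence $\F(\V(\sigma))\simeq\St$. Given a lattice $M$, choose a sum $Y$ of Weyl modules such that $\F(Y)$ has the same character as $M$. Then
\begin{equation}\label{StM}
\F(\V(\sigma)\boxtimes Y)\simeq\St\otimes\F(Y)\simeq\St\otimes M,
\end{equation}
because the last two lattices are tilting and have the same character. Any given $\lambda$ occurs in $(\St\otimes M)_\K$ for a suitable $M$. Taking the part of type $\lambda$ of the layer $\gr_{h_\lambda}$ in \eqref{StM}, we get $\F(\V(\lambda))^{\oplus m}\simeq Z(\lambda)^{\oplus m}$ with $m>0$. Hence $\F(\V(\lambda))\simeq Z(\lambda)$, and $\F$ takes values in $\mathcal C$.

For essential surjectivity we use an elementary fact. If a three term complex is finitely filtered and its associated graded complex is exact in the middle, then $\gr$ commutes with the kernel and image of the first map and with the cokernel of the second.

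Let $M\in\mathcal C$, and suppose that $\kappa>0$. Choose an exact sequence $0\to M\to I^0\to I^1\to I^2$ whose cokernels are lattices, with each $I^j$ of the form \eqref{StM}. By (Q1) the cokernels lie in $\mathcal C$, so $\gr I^\bullet$ is exact in the middle. By Corollary \ref{full}, $I^\bullet=\F(X^\bullet)$ for a complex $X^\bullet$ in $\A_\OO$. The complexes $\gr X^\bullet$ and $\gr I^\bullet$ have the same multiplicity complexes, so $\gr X^\bullet$ is exact in the middle too. Therefore $X=\ker(X^0\to X^1)$ and $X^0/X$ are filtered by Weyl modules. So $\F(X)$ is a saturated sublattice of $I^0$ which spans $M_\K$, and it equals $M$.

If $\kappa<0$, use instead a resolution $I_2\to I_1\to I_0\to M\to0$ by lattices of the form \eqref{StM}. Its kernels lie in $\mathcal C$. The same argument shows that the cokernel $X$ of the lifted map $X_1\to X_0$ is free, and $\F(X)=M$ by right exactness.

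Finally, if $\F(f)$ is an admissible surjection, then $\gr f$ is surjective, and so is $f$. Conversely, a surjection of free modules has a free kernel.
\end{proof}

\subsection{Projective objects}
Let $\mathcal P\subset\mathcal C$ consist of the tilting lattices if $\kappa>0$, and of the direct summands of the lattices $\St\otimes M$ if $\kappa<0$. By Subsect.~\ref{qg}, admissible surjections onto objects of $\mathcal P$ split, and every object of $\mathcal C$ receives an admissible surjection from $\mathcal P$. Homomorphisms from $\mathcal P$ to $\mathcal C$ commute with reduction. The reductions of the objects of $\mathcal P$ are exactly the tilting modules if $\kappa>0$, and the projective modules if $\kappa<0$.

Let $\tilde{\mathcal P}\subset\A_\OO$ be the category corresponding to $\mathcal P$ under $\F$.

\begin{lemma}\label{proj}
Let $P\in\tilde{\mathcal P}$. Then $\bar P$ is projective in $\KL^k$, and $\Hom(P,X)/\eps=\Hom(\bar P,\bar X)$ for $X\in\A_\OO$. Every object of $\KL^k$ is a quotient of such a module $\bar P$.
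\end{lemma}

\begin{proof}
We use the truncated projectives of \cite{RW}. Let $V$ be a finite dimensional $\g$-module and $b\geq0$. Induce the $\g[t]$-module $\big(U(t\g[t])/U(t\g[t])_{>b}\big)\otimes V$ to the affine algebra over $\OO$. The result is free. It has a $\Z$-grading $\deg$, with $V$ in degree $0$, such that $L_0-\deg$ is an endomorphism. Let $Q(V,r,b)\in\A_\OO$ be the direct summand on which $L_0-\deg-r$ is nilpotent modulo $\eps$. By Frobenius reciprocity,
\begin{equation}\label{trunc}
\Hom(Q(V,r,b),X)=\Hom_\g(V,X_{[r]})\qquad\text{if }X_{[r-j]}=0\text{ for all integers }j>b .
\end{equation}
The same holds over $\C$.

A finitely generated module is therefore a quotient of a finite sum $Q_b=\bigoplus_jQ(V_j,r_j,b)$, with $V_j$, $r_j$ fixed and $b$ as large as we wish. For $P\in\tilde{\mathcal P}$ the surjection $Q_b\to P$ splits, by Proposition \ref{equivO}. The right side of \eqref{trunc} is exact in $X$ and commutes with reduction. This gives the first two assertions.

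Any object of $\KL^k$ is a quotient of some $\bar Q_b$, and $Q_b$ is a quotient of an object of $\tilde{\mathcal P}$, again by Proposition \ref{equivO}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{proj} and lifting of idempotents, the projective objects of $\KL^k$ are the modules $\bar P$ with $P\in\tilde{\mathcal P}$. For such $P$ and for $X\in\A_\OO$ we have
$$\Hom(\bar P,\bar X)=\Hom(P,X)/\eps=\Hom(\F(P),\F(X))/\eps=\Hom_{U_q}(\F(\bar P),\F(\bar X)).$$
So $\F$ is an equivalence from $\mathrm{Proj}(\KL^k)$ onto the tilting modules if $\kappa>0$, and onto the projective $U_q$-modules if $\kappa<0$.

Any $M\in\KL^k$ is a quotient of a projective object by a sum of images of projective objects. The functor $\F$ preserves such presentations. Hence $\F(M)$ has a unique $U_q$-module structure, natural in $M$, which extends the structure on projectives. For $M=\bar X$ with $X\in\A_\OO$, it is the reduction of the structure on $\F(X)$.

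By its universal property, $\boxtimes$ also preserves such presentations in each variable. So $J$ descends to a natural isomorphism of $U_q$-modules for all pairs of objects. Compatibility with the associator, unit, braiding and twist holds for reductions of free modules, by Propositions \ref{monoidal} and \ref{generic}. It therefore holds for their quotients. The images of Weyl modules are given by Proposition \ref{equivO}.

(a) Let $\kappa<0$. Only finitely many $h_\lambda$ exceed a given bound, so the objects of $\KL^k$ have finite length. Thus $\F$ is a right exact functor between abelian categories with enough projectives, and it is an equivalence on projectives. Hence it is an equivalence.

(b) Let $\kappa>0$. The category $\mathcal P$ contains the unit and is closed under tensor products, so the same holds for $\mathrm{Proj}(\KL^k)$. The latter is therefore ribbon equivalent to $\Tilt(U_q)$, and projective objects are rigid. Conversely, if $X$ is rigid, then $\Hom(X,-)\simeq\Hom(V^k,-\boxtimes X^*)$ preserves surjections, because $V^k$ is projective.

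The admissible surjection $T_q(\lambda)\to\nabla_q(\lambda)$ shows that the indecomposable projective corresponding to $T_q(\lambda)$ surjects onto $\V(\lambda)$. So it is the projective cover of $L(\lambda)$.

A projective $U_q$-module is tilting, hence of the form $\F(\bar P)$. The map
$$\Hom(\bar P,M)\to\Hom_{U_q}(\F(\bar P),\F(M))$$
is bijective for projective $M$. Both sides preserve the above presentations, so it is bijective for all $M$. The left side is exact in $M$, and the projective $U_q$-modules generate $\Rep(U_q)$. Thus $\F$ is exact. Every $U_q$-module is the cokernel of a map between projective modules, so $\F$ is essentially surjective. \qed

\section{Simple affine vertex operator algebras and the proof of Theorem \ref{simple}}\label{proof2}

Let $\kappa\in\Q_{>0}$, let $\mathfrak I$ be the maximal ideal of $V^k$, and put $M^\flat=M/\mathfrak IM\in\KL_k$.

Consider the Jacobi identity for an intertwining operator and an element of $\mathfrak I$. If one of its three terms vanishes identically, so do the other two, by weak associativity and commutativity. Consequently, an intertwining operator whose target is an $L_k$-module factors through $M^\flat\otimes M'^\flat$, and a tensor product of $L_k$-modules in $\KL^k$ is an $L_k$-module. The universal property gives
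$$(M\boxtimes M')^\flat=M^\flat\boxtimes M'^\flat .$$
Both categories have their structure defined by \eqref{braid} and \eqref{assoc}. So $M\mapsto M^\flat$ is a braided tensor functor which preserves twists; compare \cite{MY}.

Composing with the equivalence of Theorem \ref{main}(b), we obtain a braided tensor functor
$$\Pi:\Tilt(U_q)\to\KL_k .$$
It is full: for projective $P$, $P'$, the map $\Hom(P,P')\to\Hom(P,P'^\flat)=\Hom(P^\flat,P'^\flat)$ is surjective. Every object of $\KL_k$ is a quotient of an object in its image.

We claim that every nonzero morphism $L_k\to M$ in $\KL_k$ has a left inverse. Since $\kappa>0$, all conformal weights are nonnegative. So $\g[t]$ annihilates $M_{[0]}$, and also the weight zero space of the contragredient $M'$. A functional on $M_{[0]}$ thus defines a map $V^k\to M'$, which factors through $L_k$. Its transpose is a map $M\to L_k'\simeq L_k$ extending the functional. Choosing the functional to be $1$ on the image of the vacuum proves the claim.

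Let $f:T\to T'$ be a morphism of tilting modules, and let $\hat f:\mathbf 1\to T'\otimes T^*$ correspond to it by duality. By definition, $f$ is not negligible if and only if $g\hat f\neq0$ for some $g:T'\otimes T^*\to\mathbf 1$. If such a $g$ exists, then $\Pi(f)\neq0$. Conversely, if $\Pi(f)\neq0$, then $\Pi(\hat f)$ has a left inverse, which has the form $\Pi(g)$ by fullness. So the kernel of $\Pi$ is the ideal of negligible morphisms, and $\Pi$ induces a fully faithful functor on $\overline{\Tilt}(U_q)$.

The latter category is semisimple, and its simple objects are the $T_q(\lambda)$ of nonzero quantum dimension. Let $T$ be one of them. A nonzero submodule of $\Pi(T)$ contains the image of a nonzero map $\Pi(T')\to\Pi(T)$, and any such map is a split surjection. Hence $\Pi(T)$ is simple.

Every object of $\KL_k$ is therefore a quotient of a finite sum of simple objects $\Pi(T)$, and so is itself such a sum. Thus $\KL_k$ is semisimple and $\overline{\Tilt}(U_q)\to\KL_k$ is an equivalence. In particular $\KL_k$ is rigid.

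Finally, $\Pi(T_q(\lambda))$ is the largest quotient of the projective cover of $L(\lambda)$ which is an $L_k$-module. It is nonzero exactly when $L(\lambda)$ is an $L_k$-module, and then it equals $L(\lambda)$. This proves Theorem \ref{simple} and Corollary \ref{integer}. \qed

\end{document}
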